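\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Reductions of $\GL_2(\Q_{p^f})$-Banach spaces of slopes less than $p/2$}
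\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p$ odd and $f\geq2$, we compute the reduction mod $p$ of the $\GL_2(\Q_{p^f})$-Banach space attached to weights $k=(k_i)$ and a Hecke eigenvalue $a_p$. We treat all weights and all slopes in $(0,p/2)$, omitting only finitely many residue classes of $a_p$ when the weight is exceptional and the slope lies in $\frac12\Z$. The reduction is taken with respect to a new lattice, and is given by generators and a complete set of relations. For non-exceptional weights and slopes outside $\frac12\Z$, all its irreducible quotients are supersingular. For generic congruence classes of weights we find the reduction in closed form, also for the standard lattice.
\end{abstract}
\maketitle

\section{Introduction}

Fix an odd prime $p$ and normalize the valuation by $v(p)=1$. To a weight $k$ and an eigenvalue $a_p$, Breuil \cite{Br} attached a Banach space representation of $\GL_2(\Q_p)$, whose reduction mod $p$ determines that of a crystalline Galois representation. This reduction has been computed one range of slopes $v(a_p)$ at a time. Buzzard--Gee \cite{BG} treated slopes in $(0,1)$. Slopes up to $2$ are studied in \cite{BGR,BhG,GM}, Arsovski \cite{Ars1,Ars2} reached slopes up to $\frac{p-1}2$ for generic classes of weights, and Bhattacharya--Ghate--Vangala \cite{BGV} consider fractional slopes less than $p-1$.

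Now let $q=p^f$ with $f\geq2$, and let $G=\GL_2(\Q_q)$ and $K=\GL_2(\Z_q)$. Let $Z$ be the center and $I$ the upper Iwahori subgroup. Given $k=(k_i)_{0\leq i<f}$ with $r_i=k_i-2\geq0$, put
\[
V=\bigotimes_i\Sym^{r_i}E^2,\qquad \Pi_{k,a_p}=\ind_{KZ}^GV/(T-a_p),\qquad \nu=v(a_p),
\]
where $E$ is a large $p$-adic field. The polynomials with integral coefficients generate the standard integral structure $\Theta_{k,a_p}\subset\Pi_{k,a_p}$, and the Banach space is the corresponding completion.

Ghate and Pandey \cite{GP} ask what the reductions of these Banach spaces are, and how far the supersingularity seen for $f=1$ persists. For slopes in $(0,1)$ they prove, under various hypotheses, that the top one or two layers of a filtration on $\bar\Theta_{k,a_p}$ are quotients of universal supersingular modules. They also show that $\bar\Theta_{k,a_p}\neq0$ for some small weights, complementing work of de Ieso \cite{Ies} and Assaf \cite{Ass}. We know of no determination in the literature of the whole reduction for unbounded weights, at any positive slope.

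When $f=1$ it is enough to find sufficiently many relations in the reduction, because the local Langlands correspondence limits the possible answers. When $f\geq2$ one must also prove that there are no further relations. We do this by changing the lattice.

We use multi-index notation: $|j|=\sum j_i$, $\binom rj=\prod\binom{r_i}{j_i}$, $X^j=\prod X_i^{j_i}$, and inequalities are componentwise. Write $j\sim j'$ if $\sum(j_i-j_i')p^i\equiv0$ mod $(q-1)$. Let $L^\circ\subset V$ be the lattice with basis
\[
e_j=\sqrt{p^{|j|}\tbinom rj}\;X^{r-j}Y^j\qquad(0\leq j\leq r),
\]
and let $\Theta^\circ_{k,a_p}\subset\Pi_{k,a_p}$ be the integral structure it generates. This is commensurable with $\Theta_{k,a_p}$, so it defines the same Banach space. Let $\chi_j$ be the mod $p$ character $h\mapsto h_{11}^{r-j}h_{22}^j$ of $I$. We call $k$ \emph{exceptional} for the slope $\nu$ if $r\sim j+j'$ for some $j,j'\geq0$ with $|j|,|j'|\leq2\nu$.

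\begin{thm}\label{A}
Let $k$ be arbitrary and let $0<\nu<p/2$. If $k$ is exceptional and $2\nu\in\Z$, assume that the residue of $a_p^2/p^{2\nu}$ avoids a certain finite set depending on $k$ and $\nu$.
\begin{enumerate}
\item Neither $\Theta^\circ_{k,a_p}$ nor $\Theta_{k,a_p}$ contains an $E$-line, and there is an exact sequence
\[
0\to\ind_{KZ}^GW_{\cA}\to\bigoplus_{j\in\cA}\ind_{IZ}^G\chi_j\to\bar\Theta^\circ_{k,a_p}\to0,
\qquad \cA=\{0\leq j\leq r:\ |j|\leq2\nu\}.
\]
Here $W_{\cA}$ is the reduction of the graph of an explicit square matrix of size $(q+1)\#\cA$.
\item If $2\nu\notin\Z$, then $\bar\Theta^\circ_{k,a_p}$ depends on $a_p$ only through $\lfloor2\nu\rfloor$. If moreover $k$ is not exceptional, all its irreducible quotients are supersingular.
\item If $\tilde r\sim r$, and $\tilde r_i\equiv r_i$ \textup{mod} $p^{\lfloor2\nu\rfloor+1}$ and $r_i,\tilde r_i\geq2\nu$ for all $i$, then $\bar\Theta^\circ_{\tilde k,a_p}\cong\bar\Theta^\circ_{k,a_p}$.
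\end{enumerate}
\end{thm}

Part (3) is an analogue of Berger's local constancy theorem \cite{Ber}, with an explicit radius.

We next compute the relations in closed form. Call $k$ \emph{generic} for the slope $\nu>0$ if
\[
r\sim b\quad\text{for a tuple $b$ with}\quad 2\nu<b_i\leq p-2\ \text{ for all }i.
\]
There are then unique integers $l_i\geq0$ with $r_i=b_i-l_i+pl_{i+1}$, the indices being read mod $f$. Let $\one=(1,\dots,1)$, and let $\one_i$ be the $i$-th unit tuple. For $j\geq0$ with $|j|\leq\nu$, the representation $\ind_I^K\chi_j$ has $2^f$ constituents $\sigma_{j,\epsilon}$, indexed by $\epsilon\in\{0,1\}^f$. Its cosocle is $\sigma_{j,0}=\Sym^{b-2j}\otimes\det^j$ (see Section \ref{s:mod}). For $m=j+\epsilon$ put
\begin{equation}\label{gamma}
\gamma_m=p^{|m|}\binom lm\Big/\binom{b+\one-m}{m}.
\end{equation}
The denominator is a unit, and $v(\gamma_m)$ grows by at least $1$ when an entry of $m$ grows by $1$ (we allow $v(0)=\infty$). Let $\beta=\mat01p0$.

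\begin{thm}\label{B}
Let $k$ be generic. Then
\[
\bar\Theta^\circ_{k,a_p}\cong\bigoplus_{0\leq j\leq r,\ |j|\leq\nu}\pi_j,
\]
where $\pi_j$ is the quotient of $\ind_{IZ}^G\chi_j$ by the explicit relations \eqref{relations}. Moreover:
\begin{enumerate}
\item $\pi_j\neq0$ if and only if $v(\gamma_j)\leq\nu\leq v(\gamma_{j+\one})$.
\item Suppose that no $v(\gamma_{j+\epsilon})$ equals $\nu$, as happens if $\nu\notin\Z$. Let $x$ be the generator of $\ind_{IZ}^G\chi_j$. Then $\pi_j$ is the largest quotient in which $\langle Kx\rangle$ involves only the $\sigma_{j,\epsilon}$ with $v(\gamma_{j+\epsilon})<\nu$, and $\langle K\beta x\rangle$ only those with $v(\gamma_{j+\epsilon})>\nu$.
\item If $v(\gamma_j)\leq\nu<v(\gamma_{j+\one_i})$ for all $i$, then $\pi_j\cong\ind_{KZ}^G\sigma_{j,0}/(T-\overline{a_p/\gamma_j})$. If $v(\gamma_{j+\epsilon})<\nu<v(\gamma_{j+\one})$ for all $\epsilon\neq\one$, then $\pi_j\cong\ind_{KZ}^G\sigma_{j,\one}/T$.
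\end{enumerate}
\end{thm}

The same modules describe the reduction of the standard lattice.

\begin{thm}\label{C}
Let $k$ be generic, with $r_i\geq p(\lfloor\nu\rfloor+1)$ for all $i$. Then $\bar\Theta_{k,a_p}$ has a decreasing filtration with graded pieces $\bigoplus_{|j|=n}\pi_j$ for $0\leq n\leq\nu$. If $\nu\notin\Z$, every irreducible quotient of $\bar\Theta_{k,a_p}$ is supersingular.
\end{thm}

For example, take $f=2$ and $1<\nu<2$ in Theorem \ref{C}, and suppose that $r_i\not\equiv b_i$ mod $p$ for $i=0,1$. Then $\bar\Theta_{k,a_p}$ is built from exactly three universal supersingular modules $\ind_{KZ}^G\sigma/T$, with
\[
\sigma=(p-1-b_0,\,p-1-b_1)\otimes{\det}^{b_0+pb_1},\qquad(b_0-2,\,b_1)\otimes\det,\qquad(b_0,\,b_1-2)\otimes{\det}^p.
\]
If one formally puts $f=1$, the eigenvalue $\overline{a_p/\gamma_j}$ in Theorem \ref{B} becomes the constant found by Arsovski \cite{Ars2} at integral slopes.

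Some cases remain open. We do not treat slopes $\geq p/2$. Nor do we treat the residue classes omitted in Theorem \ref{A}, where one expects the zig-zag phenomena asked about in \cite{GP}. For non-generic weights we describe the reduction of $\Theta^\circ_{k,a_p}$, but not that of $\Theta_{k,a_p}$.

The proof of Theorem \ref{A} rests on the fact that $L^\circ$ is self-dual up to a scalar; its basis is a $p$-adic counterpart of the Bombieri--Weyl basis for complex polynomials. The relations at a vertex of the tree then form a subspace equal to its own orthogonal complement. After splitting off trivial relations, one finds that relations at different vertices cannot cancel. The use of lattices on the edges of the tree follows Vign\'eras \cite{Vig}, and Iwahori induction was used to compute reductions for $\GL_2(\Q_p)$ by Chitrao--Ghate \cite{CG}.

For Theorem \ref{B} we regard a matrix entry as a function of the weight. Its zeros come from small weights in which a given Serre weight is absent. This idea is borrowed from the ghost conjecture of Bergdall--Pollack \cite{BeP} and the work of Liu--Truong--Xiao--Zhao \cite{LTXZ}. Its leading coefficient is found by evaluating at tamely ramified weights. The relations \eqref{relations} have the shape of those used by Breuil--Diamond \cite{BD} to define their invariants $x(J)$.

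\section{The Hecke operator at Iwahori level}

The field $E$ is a finite extension of $\Q_q$ which we enlarge freely. It has integers $\cO$, uniformizer $\varpi$ and residue field $\F$, and a bar denotes reduction mod $\varpi$. Irreducible quotients are taken over $\bar\F_p$. Representations of $K$ and $I$ are extended to $KZ$ and $IZ$ with $p$ acting trivially. A compact induction is spanned by symbols $[g,u]$ with $[gh,u]=[g,hu]$. We write $I_1$ for the pro-$p$ Sylow subgroup of $I$, and $\chi^s$ for the conjugate by $\beta$ of a character $\chi$ of $I$. Throughout, $a_p\neq0$ and $\nu>0$.

For $x\in\Q_q$ put $x^j=\prod_i\mathrm{Fr}^i(x)^{j_i}$. For $x$ in $\F_q$ or $\Z_q$, let $[x]$ be the Teichm\"uller lift of its residue. If $[x]\neq0$, then $[x]^j$ depends only on the $\sim$-class of $j$. Note that $p\one_i\sim\one_{i+1}$.

\begin{lem}\label{digits}
If $x\in\Z^f$, $x\sim0$ and $-p<x_i<p$ for all $i$, then $x=0$ or $x=\pm(p-1)\one$.
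\end{lem}

\begin{proof}
The sum $\sum x_ip^i$ is $0$ or $\pm(q-1)$. In the first case the first nonzero entry, if there were one, would be divisible by $p$. In the second case all entries are extremal.
\end{proof}

We view $V$ as the polynomials homogeneous of degree $r_i$ in $X_i,Y_i$. A matrix $h$ acts by $u\mapsto u(h_{11}X+h_{21}Y,\,h_{12}X+h_{22}Y)$, through $\mathrm{Fr}^i$ on the $i$-th pair of variables. Put $\tau u=u(pY,X)$, and put $g_z=\mat{[z]}110$ for $z\in\F_q$. The $g_z$ and the identity represent $K/I$, and the usual formula for $T$ (see \cite[\S2]{GP}) reads
\begin{equation}\label{T}
T[g,u]=\sum_{h\in K/I}[gh\beta,\tau h^{-1}u]
=[g\beta,\tau u]+\sum_{z\in\F_q}\bigl[g\mat p{[z]}01,\ u(X,-[z]X+pY)\bigr].
\end{equation}
Define $\Sigma\colon\ind_I^KV\to V$ and $\Delta\colon V\to\ind_I^KV$ by
\[
\Sigma[h,u]=hu,\qquad\Delta u=\sum_{h\in K/I}[h,h^{-1}u].
\]
We use the same letters after inducing to $G$. Let $\iota[g,u]=[g\beta,\tau u]$, an endomorphism of $\ind_{IZ}^GV$. Then $T=\Sigma\iota\Delta$. Put $S=\Delta\Sigma$.

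Let $L\subset V$ be an $I$-stable lattice, and let $\Theta(L)$ be the image of $\ind_{IZ}^GL$ in $\Pi_{k,a_p}$. Put
\[
L'=\tau^{-1}L,\qquad M=\ind_I^KL,\qquad M'=\ind_I^KL',\qquad W=\{(x,y)\in M\oplus M':Sx=a_py\}.
\]
The $K$-module $W$ is saturated in $M\oplus M'$ and has the same rank as $M$. Consider
\[
d\colon\ind_{KZ}^GW\longrightarrow\ind_{IZ}^GL,\qquad(x,y)\longmapsto x-\iota y.
\]

\begin{prop}\label{present}
Suppose that $\bar d$ is injective. Then $\bar\Theta(L)\cong\coker\bar d$, and this is nonzero. If also $a_p\neq\pm(q+1)p^{|r|/2}$, then $\Theta(L)$ contains no $E$-line.
\end{prop}

\begin{proof}
Over $E$, the first projection identifies $d$ with the endomorphism $1-a_p^{-1}\iota\Delta\Sigma$ of $\ind_{IZ}^GV$. This is the identity on $\ker\Sigma$, and it induces $1-a_p^{-1}T$ on the quotient $\ind_{KZ}^GV$. Hence $\coker d\otimes E=\Pi_{k,a_p}$. Since $\bar d$ is injective, $\coker d$ is torsion free, so it equals $\Theta(L)$.

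Suppose that $\coker\bar d=0$. Then $d$ is bijective on $\varpi$-adic completions. As $1-AB$ is invertible if and only if $1-BA$ is, $T-a_p$ is invertible on the Banach completion $\mathcal C$ of $\ind_{KZ}^GV$. It is therefore invertible on $\mathrm{Hom}_K(V,\mathcal C)$.

The $K$-maps from $V$ to the functions supported on a given sphere of the tree form a space of dimension at most one, because $V$ is absolutely irreducible under every open subgroup of $K$. The map $u\mapsto T^n[1,u]$ is integral for the standard lattice and is supported in radius $\leq n$. Its component in radius $n$ has norm one, as one sees by taking $u=X^r$. So these maps are an orthonormal basis, and $\mathrm{Hom}_K(V,\mathcal C)$ is the Tate algebra $E\langle T\rangle$. But $T-a_p$ is not a unit there, a contradiction.

Finally, if $a_p\neq\pm(q+1)p^{|r|/2}$, then $\Pi_{k,a_p}$ is the tensor product of an irreducible algebraic representation and an irreducible principal series, and is irreducible (see \cite[\S1.3]{Ass}). The proper $G$-stable subspace $\bigcap_n\varpi^n\Theta(L)$ is thus zero.
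\end{proof}

Let $\cN=IZ\cup IZ\beta$, so that $G/\cN$ is the set of unoriented edges of the tree. Let $\beta$ act on $D=\bar L\oplus\bar L'$ by $\beta(x,y)=(-\tau y,-\tau^{-1}x)$. The map $(x,y)\mapsto[1,x]-[\beta,\tau y]$ identifies $D$ with $\ind_{IZ}^{\cN}\bar L$. Thus $\bar W\subset\ind_I^KD$, and $\bar d$ is the natural map $\ind_{KZ}^G\bar W\to\ind_{\cN}^GD$.

\begin{lem}\label{leaf}
Let $D_2$ be a representation of $\cN$, and let $U\subset\ind_I^KD_2$ be a subrepresentation with $U\cap[1,D_2]=0$. Then the image in $\ind_{\cN}^GD_2$ of any nonzero $\phi\in\ind_{KZ}^GU$ is nonzero on at least two edges.
\end{lem}

\begin{proof}
At each vertex of its support, $\phi$ has a nonzero component along at least two edges. This settles the case of a single vertex. Otherwise, the convex hull of the support has at least two leaves. At each leaf, $\phi$ has a nonzero component along an edge which leaves the hull, and no other vertex of the support contributes to that edge.
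\end{proof}

\section{A self-dual lattice}

All our lattices will be \emph{monomial}: for some $\rho_j\in E^\times$, the lattices $L$ and $L'$ have bases
\[
e_j=\rho_jX^{r-j}Y^j,\qquad e_j'=\tau^{-1}e_j=p^{-|j|}\rho_jX^jY^{r-j}\qquad(0\leq j\leq r).
\]
For $h\in K$, let $s_{j'j}(h)$ be the coefficient of $e'_{j'}$ in $he_j$. Then
\begin{gather}
s_{j'j}(h)=p^{|j'|}\frac{\rho_j}{\rho_{j'}}\sum_t\binom{r-j}t\binom j{j'-t}h_{11}^t\,h_{12}^{j'-t}\,h_{21}^{r-j-t}\,h_{22}^{j-j'+t},\label{s}\\
S[g,e_j]=\sum_{h\in K/I}\sum_{j'}s_{j'j}(h^{-1}g)\,[h,e'_{j'}].\label{S}
\end{gather}
Note that $s_{jj}$ does not depend on the $\rho$'s.

Call an element of $E$ \emph{negligible} if its valuation exceeds $\nu$. The subspace $\bar W$ is unchanged when the entries of $S\colon M\to M'\otimes E$ are altered by negligible amounts. Indeed, replacing $S$ by $S+a_p\varpi R$, with $R$ integral, moves $W$ by the automorphism $(x,y)\mapsto(x,y+\varpi Rx)$.

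For the rest of this section $L=L^\circ$, so $\rho_j^2=p^{|j|}\binom rj$. Recall the invariant pairing on $V$, given by
\[
\langle X^{r-j}Y^j,\ X^{j'}Y^{r-j'}\rangle=\delta_{jj'}(-1)^{|j|}\tbinom rj^{-1}.
\]
It is $(-1)^{|r|}$-symmetric and satisfies $\langle hu,hu'\rangle=(\det h)^r\langle u,u'\rangle$. By our choice of $\rho_j$,
\begin{equation}\label{dual}
\langle e_j,e'_{j'}\rangle=(-1)^{|j|}\delta_{jj'}.
\end{equation}
So $L'$ is the dual lattice of $L$. Comparing $e_j$ with $e'_{r-j}$ gives $L=p^{|r|/2}L'$.

\begin{lem}\label{bound}
The lattice $L=L^\circ$ is $I$-stable, with $\bar L=\bigoplus_j\chi_j$ and $\bar L'=\bigoplus_j\chi_j^s$. Moreover, $v(s_{j'j}(h))\geq(|j|+|j'|)/2$ for all $h\in K$.
\end{lem}

\begin{proof}
The coefficient of $e_{j-t}$ in $\mat1x01e_j$, and that of $e_{j+t}$ in $\mat10{px}1e_j$, have squares
\[
p^{|t|}x^{2t}\binom jt\binom{r-j+t}t\qquad\text{and}\qquad p^{|t|}x^{2t}\binom{r-j}t\binom{j+t}t.
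\]
This proves the first assertions. By \eqref{dual}, $s_{j'j}(h)=\pm\langle e_{j'},he_j\rangle=\pm(\det h)^rs_{jj'}(h^{-1})$. By \eqref{s}, the product $s_{j'j}(h)s_{jj'}(h^{-1})$ is divisible by $p^{|j|+|j'|}$.
\end{proof}

Extend the pairing to $\ind_I^KV$ by declaring distinct cosets orthogonal and putting $\langle[h,u],[h,u']\rangle=\langle hu,hu'\rangle$. Then $\langle x,Sx'\rangle=\langle\Sigma x,\Sigma x'\rangle$. Hence $W$ is isotropic for the form
\[
\omega\bigl((x,y),(x',y')\bigr)=\langle x,y'\rangle-(-1)^{|r|}\langle x',y\rangle
\]
on $M\oplus M'$. This form is perfect by \eqref{dual}, and is symmetric or alternating. Counting dimensions gives
\begin{equation}\label{lagr}
\bar W=\bar W^\perp.
\end{equation}
The same formula defines $\omega$ on $D$. Put $Q(w,w')=\omega(w,\beta w')$ for $w,w'\in D$. In the coordinates $w=\sum x_je_j+\sum y_je_j'$ we have
\begin{equation}\label{Q}
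Q(w,w')=-\sum_j(-1)^{|j|}\bigl(x_jx_j'-(-1)^{|r|}y_jy_j'\bigr).
\end{equation}
As $Q$ is symmetric, $\beta$ preserves $\omega$ up to sign. So $\cN$ acts on $(D,\omega)$ by similitudes.

\begin{prop}\label{criterion}
Let $B=\{w\in D:[1,w]\in\bar W\}$. If $Q$ is nondegenerate on $B$, then $\bar d$ is injective.
\end{prop}

\begin{proof}
The $I$-stable subspaces $B$ and $\beta B$ are isotropic for $\omega$, and by hypothesis $\omega$ pairs them perfectly. So $D_1=B\oplus\beta B$ is nondegenerate, and $D=D_1\oplus D_2$ as an $\cN$-module, where $D_2=D_1^\perp$. Since $B^\perp=B\oplus D_2$, it follows from \eqref{lagr} that
\[
\ind_I^KB\subset\bar W\subset\ind_I^K(B\oplus D_2).
\]
Thus $\bar W=\ind_I^KB\oplus U$ with $U\subset\ind_I^KD_2$, and $U\cap[1,D_2]=0$ by the definition of $B$. Now $\bar d$ is the direct sum of the isomorphism $\ind_{IZ}^GB\to\ind_{\cN}^GD_1$ and a map which is injective by Lemma \ref{leaf}.
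\end{proof}

\section{Arbitrary weights}

We keep $L=L^\circ$ and assume that $\nu<p/2$. Put $\cI_j=\ind_I^K\chi_j$ and $\cI_j'=\ind_I^K\chi_j^s$, so that $\bar M=\bigoplus\cI_j$ and $\bar M'=\bigoplus\cI'_j$. Let $S_{\cA}$ be the part of the matrix \eqref{S} with $j,j'\in\cA$. Define $W_{\cA}\subset\bigoplus_{j\in\cA}(\cI_j\oplus\cI_j')$ to be the reduction of the module of integral solutions of $S_{\cA}x=a_py$. All the other entries of $S$ are negligible by Lemma \ref{bound}, so
\begin{equation}\label{trunc}
\bar W=W_{\cA}\oplus\bigoplus_{j\notin\cA}\cI_j.
\end{equation}
By Lemma \ref{digits}, the characters $\chi_j$ with $j\in\cA$ are distinct. This uses $2\nu<p$ and $f\geq2$.

The lattices $M,M'$ and the map $S$ are defined over $\Q_q(\sqrt p)$. So there are bases $(x_n)$ of $M$ and $(y_n)$ of $M'$ with $Sx_n=\delta_ny_n$ and $v(\delta_n)\in\frac12\Z\cup\{\infty\}$. If $2\nu\notin\Z$, it follows that
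\begin{equation}\label{split}
\bar W=P\oplus P',\qquad P=\langle\bar x_n:v(\delta_n)>\nu\rangle\subset\bar M,\qquad P'=\langle\bar y_n:v(\delta_n)<\nu\rangle\subset\bar M'.
\end{equation}
These are steps in the Jantzen filtrations of $S$. By \eqref{lagr}, each is the annihilator of the other.

\begin{proof}[Proof of Theorem \ref{A}]
(1) We check the hypothesis of Proposition \ref{criterion}. By \eqref{trunc}, $B=B_{\cA}\oplus\bigoplus_{j\notin\cA}\F e_j$, where $B_{\cA}$ involves only indices in $\cA$. The space $B_{\cA}$ is the sum of its $I$-eigenspaces, and all these summands of $B$ are orthogonal for the diagonal form \eqref{Q}. Each eigenspace lies in the span of at most one $e_j$ and at most one $e'_{j'}$. Both can occur only if $\chi_j=\chi_{j'}^s$, that is, if $r\sim j+j'$, and then $|r|\equiv|j|+|j'|$ mod $2$. Hence $Q$ is nondegenerate on $B$ unless some eigenspace is a line
\[
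\F(e_j+ce'_{j'})\qquad\text{with }r\sim j+j'\text{ and }c^2=1.
\]
This cannot happen if $k$ is not exceptional. By \eqref{split}, it cannot happen if $2\nu\notin\Z$.

In the remaining case, multiplying $a_p$ by a unit $u$ moves $\bar W$ by $(x,y)\mapsto(x,\bar u^{-1}y)$. So each $j\in\cA$ excludes at most one value of the residue of $a_p^2/p^{2\nu}$. These values, together with $1$, form the finite set in the theorem. We include $1$ to rule out $a_p=\pm(q+1)p^{|r|/2}$, which can only occur when $k$ is exceptional and $2\nu\in\Z$. Part (1) now follows from \eqref{trunc} and Propositions \ref{criterion} and \ref{present}.

(2) The first assertion follows from \eqref{split}. For the second we recall a consequence of the classification of Barthel--Livn\'e \cite{BL}. Let $\pi$ be irreducible, with a central character, and not supersingular. Suppose that $0\neq x\in\pi$ is an $I$-eigenvector with character $\chi\neq\chi^s$. Then $\pi$ is a principal series, and
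\begin{equation}\label{BL}
\pi^{I_1}=\langle x,\beta x\rangle,\quad\text{and one of $\langle Kx\rangle$, $\langle K\beta x\rangle$ has dimension $q+1$.}
\end{equation}
Suppose that such a $\pi$ is a quotient of $\bar\Theta^\circ_{k,a_p}$. Some $[1,e_j]$ with $j\in\cA$ has nonzero image $x$. Since $k$ is not exceptional, the characters $\chi_{j'}$ and $\chi_{j'}^s$ for $j'\in\cA$ are all distinct. So \eqref{BL} applies, and the other $[1,e_{j'}]$ map to zero. The maps $\cI_j\to\langle Kx\rangle$ and $\cI'_j\to\langle K\beta x\rangle$ therefore kill the projections of $P$ and $P'$, and one of these maps is injective.

If the second is injective, then $P'$ projects to zero in $\cI'_j$. Its annihilator $P$ then contains $\cI_j$, so $x=0$. If the first is injective, we get $\beta x=0$ in the same way. Both conclusions are absurd.

(3) The set $\cA$ and the characters $\chi_j$ are the same for both weights. It suffices to show that the two matrices $S_{\cA}$ have negligible difference. Take $\rho_j=\prod_i\prod_{0\leq n<j_i}\sqrt{p/(n+1)}\,\sqrt{r_i-n}$, and similarly for $\tilde r$. As $v(r_i-\tilde r_i)>2\nu$, we may choose the signs so that each $\sqrt{r_i-n}-\sqrt{\tilde r_i-n}$ is negligible.

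For $h\in I$, the entry $s_{j'j}(h)$ is negligible, since $L=p^{|r|/2}L'$ and $|r|>2\nu$. Let $h\notin I$. In \eqref{s} we have $j_i'-j_i\leq t_i\leq j_i'<p$. So the factors $\sqrt{r_i-n}$ in the denominator of $\rho_j/\rho_{j'}$ cancel against factors of $\binom{r-j}t$. Thus $s_{j'j}(h)$ is $h_{21}^r$ times a polynomial in the $\sqrt{r_i-n}$ whose coefficients are integral and independent of $r$. Since $h_{21}^r-h_{21}^{\tilde r}$ is negligible, we are done.
\end{proof}

\section{Serre weights in principal series and symmetric powers}\label{s:mod}

From now on $k$ is generic, and $N=\lfloor\nu\rfloor+1$. For $y\in\Z_p^f$ define $r(y)$ by $r(y)_i=b_i-y_i+py_{i+1}$. If $c\geq0$ and $c\sim b$, then $c=r(y)$ for
\[
y_i=\frac1{q-1}\sum_{n=0}^{f-1}p^n(c_{i+n}-b_{i+n}),
\]
and these are integers greater than $-1$. Hence $|c|=|b|+(p-1)|y|\geq|b|>4\nu$. This gives the tuple $l$ with $r=r(l)$, and it shows that generic weights are not exceptional.

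We recall the constituents of a principal series of $\GL_2(\F_q)$ (see \cite[Proposition 1.1]{Dia} and \cite[\S2]{BP}). Let $\chi(h)=h_{11}^{c+j}h_{22}^j$, where $0\leq c_i\leq p-1$ and $c\neq(p-1)\one$. Then $\ind_I^K\chi$ and $\ind_I^K\chi^s$ are multiplicity free and have the same constituents. These are indexed by $\epsilon\in\{0,1\}^f$, and are the tensor products over $i$ of the $i$-th Frobenius twists of
\begin{equation}\label{JH}
\begin{cases}
\Sym^{c_i-\epsilon_i}\otimes\det^{j_i}&\text{if }\epsilon_{i+1}=0,\\
\Sym^{p-2-c_i+\epsilon_i}\otimes\det^{j_i+c_i+1-\epsilon_i}&\text{if }\epsilon_{i+1}=1.
\end{cases}
\end{equation}
Products containing $\Sym^{-1}$ are omitted.

For $j\geq0$ with $|j|\leq\nu$ we take $c=b-2j$, and call the resulting weights $\sigma_{j,\epsilon}$. Here $1\leq c_i\leq p-2$, so none is omitted. The cosocle of $\cI_j$ is $\sigma_{j,0}$ and its socle is $\sigma_{j,\one}$. For $\cI_j'$ the two are exchanged.

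\begin{lem}\label{disjoint}
Let $j,j'\geq0$ with $|j|+|j'|\leq2\nu$. If $\cI_j$ and $\cI_{j'}$ have a common constituent, then $j=j'$.
\end{lem}

\begin{proof}
We may assume that $|j|\leq\nu$. Let the constituent be $\sigma_{j,\epsilon}=\Sym^n\otimes\det^z$. By \eqref{JH},
\[
z\sim j+\sum_{i\in R}(p-1-n_i)\one_i\sim j'+\sum_{i\in R'}(p-1-n_i)\one_i,
\]
where $R=\{i:\epsilon_{i+1}=1\}$ and $R'$ is some set. Put $\eta_i=1$ if $i-1\in R'\setminus R$, and $\eta_i=0$ otherwise, so that $\epsilon_i+\eta_i\leq1$. Subtracting and using $p\one_i\sim\one_{i+1}$, we get $x\sim0$, where
\[
x_i=\begin{cases}
b_i+1-j_i-j_i'-\epsilon_i-\eta_i&\text{if $i$ lies in exactly one of $R,R'$},\\
j_i-j_i'-\eta_i&\text{otherwise}.
\end{cases}
\]
Entries of the first kind lie in $[1,p-1]$, and those of the second kind in $[2-p,p-2]$. By Lemma \ref{digits}, $x=0$ or $x=(p-1)\one$. In the first case $R=R'$, and so $j=j'$. In the second case all entries are of the first kind, and $j=j'=0$.
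\end{proof}

\begin{lem}\label{small}
Let $y\in\Z^f$ with $y\geq0$ and $|y|\leq\nu$. The constituents of $\Sym^{r(y)}\F^2$ are the $\sigma_{j,\epsilon}$ with $j+\epsilon\leq y$.
\end{lem}

\begin{proof}
For $0\leq c\leq p-2$ and $n\geq0$, sorting monomials by the last digit of the exponent of $Y$ gives the character identity
\[
[\Sym^{c+pn}]=[\Sym^c]\,[\Sym^n]^{\mathrm{Fr}}+[\Sym^{p-2-c}\otimes{\det}^{c+1}]\,[\Sym^{n-1}]^{\mathrm{Fr}}.
\]
Apply this to the $i$-th factor, with $c=b_i-y_i$ and $n=y_{i+1}$, and let $\epsilon_{i+1}\in\{0,1\}$ record which term is chosen. We obtain a sum over $\epsilon\leq y$ of tensor products. In the term $\epsilon$, the $i$-th factor is $\Sym^{y_i-\epsilon_i}$ tensored with
\[
\Sym^{b_i-y_i}\quad(\epsilon_{i+1}=0)\qquad\text{or}\qquad\Sym^{p-2-b_i+y_i}\otimes{\det}^{b_i-y_i+1}\quad(\epsilon_{i+1}=1).
\]
In both cases $y_i-\epsilon_i$ is at most the other degree. So the Clebsch--Gordan rule gives the sum of the terms \eqref{JH} with $c_i=b_i-2j_i$ and $0\leq j_i\leq y_i-\epsilon_i$.
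\end{proof}

\section{Jacobi sums and interpolation in the weight}

\subsection{Jacobi sums}
Fix a primitive $p$-th root of unity $\zeta$, and put
\[
\fg(n)=\sum_{z\in\F_q^\times}[z]^n\zeta^{\mathrm{Tr}\,z},\qquad F_n=\sum_{z\in\F_q^\times}[z]^ng_z\in\cO[K].
\]
Let $0\leq n_i\leq p-1$ with $n\not\sim0$, and write $n!=\prod n_i!$. Stickelberger's congruence \cite[Ch.~1, Theorem 2.1]{La} and the identity $\fg(n)\fg(-n)=(-1)^{|n|}q$ give, up to factors in $1+\varpi\cO$,
\begin{equation}\label{stick}
\fg(-n)=-\frac{(\zeta-1)^{|n|}}{n!},\qquad\fg(n)=-\frac{q\,n!}{(1-\zeta)^{|n|}}.
\end{equation}

The \emph{$\xi$-eigenspace} of a $K$-module is the part on which $\mat100{[z]}$ acts by $[z]^\xi$ for all $z\in\F_q^\times$. Let $\psi(h)=[h_{11}]^\alpha[h_{22}]^{\alpha'}$ be an $\cO$-valued character of $I$ with $\alpha\not\sim\alpha'$. The intertwiner $\cT\colon\ind_I^K\psi\to\ind_I^K\psi^s$ with $\cT[1,1]=\sum_z[g_z,1]$ is given by
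\[
\cT[g,1]=\sum_{h\in K/I}\vartheta(h^{-1}g)[h,1],
\]
where $\vartheta(g)=[g_{21}]^{\alpha-\alpha'}[-\det g]^{\alpha'}$ for $g\notin I$, and $\vartheta=0$ on $I$.

Suppose that $\xi\not\sim\alpha,\alpha'$. Then the $\xi$-eigenspaces of the source and the target have rank one, with bases $F_{\xi-\alpha}[1,1]$ and $F_{\xi-\alpha'}[1,1]$. Reading off the coefficient of $[g_1,1]$, we see that $\cT$ acts in these bases by
\begin{equation}\label{jacobi}
(-1)^{|\alpha|}\sum_{z\neq0,1}[z]^{\xi-\alpha}[1-z]^{\alpha-\alpha'}=(-1)^{|\alpha|}\,\frac{\fg(\xi-\alpha)\,\fg(\alpha-\alpha')}{\fg(\xi-\alpha')}.
\end{equation}
For $|j|\leq\nu$, let $\cJ_j(\xi)$ be this number for $(\alpha,\alpha')=(b-j,j)$, in which case $\psi$ lifts $\chi_j$. We say that $\xi$ has \emph{type $\epsilon$ for $j$} if $\xi\not\sim j,b-j$ and $\xi$ occurs in $\sigma_{j,\epsilon}$.

\begin{lem}\label{type}
If $\xi$ has type $\epsilon$ for $j$, then $v(\cJ_j(\xi))=|\epsilon|$. Given $j$ and $\epsilon$, there is a $\xi$ which has type $\epsilon$ for every $n$ with $0\leq n\leq j$.
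\end{lem}

\begin{proof}
By \eqref{JH}, the $\xi$ occurring in $\sigma_{j,\epsilon}$ are represented by the tuples with
\[
j_i\leq\xi_i\leq b_i-j_i-\epsilon_i\quad(\epsilon_{i+1}=0),\qquad b_i+1-j_i-\epsilon_i\leq\xi_i\leq p-1+j_i\quad(\epsilon_{i+1}=1).
\]
The classes of $\xi-j$ and $b-j-\xi$ then have digits $\xi_i-j_i$ and $b_i-j_i-\xi_i-\epsilon_i+p\epsilon_{i+1}$. These digits have total sum $|b-2j|+(p-1)|\epsilon|$, so \eqref{stick} gives the valuation.

For the second assertion, take $\xi=j+\one_0$ if $\epsilon=0$, and $\xi=(p-1)\one-\one_0$ if $\epsilon=\one$. Otherwise take $\xi_i=j_i$ when $\epsilon_{i+1}=0$, and $\xi_i=p-1$ when $\epsilon_{i+1}=1$. The inequalities then hold with any $n\leq j$ in place of $j$. Since $f\geq2$, neither string of digits is $0$ or $(p-1)\one$.
\end{proof}

\subsection{A matrix entry as a function of the weight}
The ring $\Lambda=\cO[[K]]$ of $\cO$-valued measures on $K$ is semiperfect, and its simple modules are the Serre weights. Each primitive idempotent $\kappa\in\Lambda$ belongs to one weight $\sigma$. For a finite-dimensional $\F$-representation $U$, the dimension of $\kappa U$ is then the multiplicity of $\sigma$ in $U$.

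Fix $j$ with $|j|\leq\nu$, fix $\epsilon$, and choose $\xi$ as in Lemma \ref{type}. Write the projector onto the $\xi$-eigenspace as a sum of orthogonal primitive idempotents of $\Lambda$. For $0\leq n\leq j$, exactly one of these belongs to $\sigma_{n,\epsilon}$; call it $\kappa_n$. The $\kappa_n$ are distinct by Lemma \ref{disjoint}, and $\kappa_n$ is the identity on the $\xi$-eigenlines of $\cI_n$ and $\cI_n'$. Put
\[
\mu_n=g_1^{-1}\kappa_nF_{\xi-b+n}\in\Lambda.
\]

\begin{prop}\label{entry}
Assume that $j\leq r$. Then, for some $u\in1+\varpi\cO$,
\[
\int_Ks_{jj}\,d\mu_j\equiv u\,\gamma_{j+\epsilon}\,p^{-|\epsilon|}\cJ_j(\xi)\mod p^N.
\]
\end{prop}

\begin{proof}
\emph{Step 1: interpolation.} For a unit $x$, put $\langle x\rangle=x/[x]$. For $n\leq j$, $y\in\Z_p^f$ and $h\in K\setminus I$, put
\[
\phi_n(y,h)=p^{|n|}\,[h_{21}]^b\,\langle h_{21}\rangle^{r(y)}\sum_{0\leq t\leq n}\binom{r(y)-n}t\binom nt\,h_{11}^t\,h_{12}^{n-t}\,h_{21}^{-n-t}\,h_{22}^t.
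\]
Put $\phi_n(y,h)=0$ for $h\in I$, and let $\lambda_n(y)=\int\phi_n(y,h)\,d\mu_n(h)$.

Suppose that $y\geq0$ is integral and $r(y)\geq n$. By \eqref{s}, the function $s_{nn}$ for the weight $r(y)$ agrees with $\phi_n(y,\cdot)$ outside $I$. On $I$ it is divisible by $p^{|r(y)|-|n|}$, hence by $p^N$. So
\begin{equation}\label{special}
\lambda_n(y)\equiv\int s_{nn}\,d\mu_n\mod p^N\qquad\text{in weight }r(y).
\end{equation}

Expand $\langle x\rangle^{r(y)}=\sum_w\binom{r(y)}w(\langle x\rangle-1)^w$. Modulo $p^N$ only the terms with $|w|<N$ matter, and all the factorials which occur are units. Thus $\phi_n$ is congruent to a polynomial in $py_0,\dots,py_{f-1}$ whose coefficients are continuous $\cO$-valued functions of $h$. Integrating, we find $A_{n,w}\in\cO$ such that
\[
\lambda_n(y)\equiv\sum_{|w|\leq\nu}A_{n,w}\,p^{|w|}\binom yw\mod p^N\qquad\text{for all }y\in\Z_p^f.
\]

\emph{Step 2: zeros.} Put $m=n+\epsilon$. Let $y\geq0$ be integral, with $|y|\leq\nu$ and $y\not\geq m$. Then $r(y)\geq n$. By Lemmas \ref{disjoint} and \ref{small}, $\sigma_{n,\epsilon}$ does not occur in $\Sym^{r(y)}\F^2$. So $\kappa_n$, and hence $\mu_n$, kills $\Sym^{r(y)}E^2$. By \eqref{special}, $\lambda_n(y)\equiv0$ mod $p^N$.

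Modulo $p^N$, the coefficient $A_{n,w}p^{|w|}$ is an integer combination of the values $\lambda_n(y)$ with $0\leq y\leq w$. It therefore vanishes unless $w\geq m$. If $|m|>\nu$, we conclude that $\lambda_n\equiv0$. For $n=j$ this proves the proposition when $|j+\epsilon|>\nu$, since both sides then vanish.

Assume from now on that $|j+\epsilon|\leq\nu$. For $w\geq m$ we have $\binom yw=\binom ym\binom{y-m}{w-m}/\binom wm$, and $\binom wm$ is a unit. Hence
\begin{equation}\label{leading}
\lambda_n(y)\in p^{|n+\epsilon|}\binom y{n+\epsilon}\bigl(A_{n,n+\epsilon}+p\cO\bigr)+p^N\cO.
\end{equation}
Let $U_n\in\F$ be the residue of $A_{n,n+\epsilon}\,p^{|\epsilon|}/\cJ_n(\xi)$. By \eqref{special} and \eqref{leading} at $y=l$, it remains to prove that
\begin{equation}\label{U}
U_n=\binom{b+\one-n-\epsilon}{n+\epsilon}^{-1}\qquad(0\leq n\leq j).
\end{equation}

\emph{Step 3: tamely ramified weights.} Fix $c$ with $0\leq c\leq j$. Let $y\in\Z_p^f$ be the solution of $r(y)=c$, so that $y\equiv b-c$ mod $p$. In this step $e_n,e_n'$ denote the bases of the lattices $L^\circ$ and $\tau^{-1}L^\circ$ in $V_c=\Sym^cE^2$. Put $\psi(h)=[h_{11}]^{b-c}$ and
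\[
M_c=\ind_I^K(L^\circ\otimes\psi),\qquad M_c'=\ind_I^K(\tau^{-1}L^\circ\otimes\psi^s).
\]
Their reductions are $\bigoplus_{n\leq c}\cI_n$ and $\bigoplus_{n\leq c}\cI_n'$. The rule $[g,e]\mapsto ge\otimes[g,1]$ embeds $M_c$ in $V_c\otimes\ind_I^K\psi$ and $M_c'$ in $V_c\otimes\ind_I^K\psi^s$. The $K$-map $S_c=1\otimes\cT$ is then given by \eqref{S}, with $s_{j'j}$ replaced by $\vartheta s_{j'j}$. Its diagonal coefficients are $\vartheta s_{nn}=\phi_n(y,\cdot)$.

The $\xi$-eigenspaces of $M_c$ and $M'_c$ have bases
\[
x_n=F_{\xi-b+n}[1,e_n],\qquad x_n'=F_{\xi-n}[1,e_n']\qquad(0\leq n\leq c).
\]
We compute the determinant of $S_c$ in these bases in two ways.

First, $\kappa_nx_n\equiv x_n$ and $\kappa_nx'_n\equiv x'_n$ mod $\varpi$, and these vectors generate the rank one modules $\kappa_nM_c$ and $\kappa_nM_c'$. So $S_c\kappa_nx_n$ is a multiple of $\kappa_nx_n'$. The coefficient of $[g_1,e_n']$ is $\lambda_n(y)$ in the former, and is $1$ mod $\varpi$ in the latter. Hence the determinant is $\prod_{n\leq c}\lambda_n(y)$, up to a factor in $1+\varpi\cO$.

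Second, consider the vectors
\[
w_n=X^nY^{c-n}\otimes F_{\xi-b+n}[1,1],\qquad w_n'=X^nY^{c-n}\otimes F_{\xi-c+n}[1,1].
\]
Since $g_zu=u([z]X+Y,X)$, we have
\[
x_n=\rho_n(w_n+\cdots),\qquad x_n'=p^{-|n|}\rho_n(w'_{c-n}+\cdots),
\]
where the dots involve only larger indices. Moreover, $S_cw_n$ is $w_n'$ times the Jacobi sum \eqref{jacobi} with $(\alpha,\alpha',\xi)$ replaced by $(b-c,\,0,\,\xi-c+n)$. That formula applies because $\xi\not\sim b-n$ and $\xi\not\sim c-n$. The permutation $n\mapsto c-n$ is a product of reversals of intervals, and has sign $\prod_{n\leq c}(-1)^{|c-n|}$. So the determinant is
\[
\prod_{n\leq c}p^{|n|}(-1)^{|b-n|}\,\frac{\fg(\xi-b+n)\,\fg(b-c)}{\fg(\xi-n)}=\prod_{n\leq c}p^{|n|}\cJ_n(\xi)\,\frac{\fg(b-c)}{\fg(b-2n)}.
\]

Compare the two answers, using \eqref{leading}, \eqref{stick} and $\sum_{n\leq c}|b-c|=\sum_{n\leq c}|b-2n|$. This gives
\begin{equation}\label{recursion}
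\prod_{n\leq c}\binom{b-c}{n+\epsilon}U_n=\prod_{n\leq c}\frac{(b-c)!}{(b-2n)!}\qquad\text{in }\F^\times.
\end{equation}

\emph{Step 4: solving the recursion.} The identities \eqref{recursion} for $0\leq c\leq j$ determine the $U_n$ inductively. So it suffices to check that the values \eqref{U} satisfy them. Both sides factor over $i$, so we may treat $b,c,\epsilon$ as single integers. The identity to be checked is then
\[
\prod_{n=0}^c(b+1-2n-2\epsilon)!\,(b-2n)!=\prod_{n=0}^c(b-c-n-\epsilon)!\,(b+1-n-\epsilon)!.
\]
For $\epsilon\in\{0,1\}$, each side is the product of $t!$ over $b-2c-\epsilon\leq t\leq b+1-\epsilon$.
\end{proof}

\section{Generic weights}

\begin{defn}
Let $j\geq0$ with $|j|\leq\nu$, and let $x=[1,e_j]$ be the generator of $\ind_{IZ}^G\chi_j$. For $\xi$ of type $\epsilon$ for $j$, put
\[
c_j(\xi)=\frac{\gamma_{j+\epsilon}}{a_p}\cdot\frac{\cJ_j(\xi)}{p^{|\epsilon|}}.
\]
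The second factor is a unit. We define $\pi_j$ to be the quotient of $\ind_{IZ}^G\chi_j$ by the relations
\begin{equation}\label{relations}
\begin{cases}
F_{\xi-b+j}\,x=\overline{c_j(\xi)}\;F_{\xi-j}\,\beta x&\text{if }c_j(\xi)\in\cO,\\
F_{\xi-j}\,\beta x=0&\text{if }c_j(\xi)\notin\cO,
\end{cases}
\end{equation}
for all $\xi\not\sim j,b-j$.
\end{defn}

Let $w_j(\xi)\in\cI_j\oplus\cI_j'$ be $\bigl(F_{\xi-b+j}[1,e_j],\ \overline{c_j(\xi)}F_{\xi-j}[1,e_j']\bigr)$ in the first case, and $\bigl(0,F_{\xi-j}[1,e_j']\bigr)$ in the second. Let $W_j$ be the $K$-module generated by these vectors. Then $\pi_j$ is the cokernel of the map $d_j\colon\ind_{KZ}^GW_j\to\ind_{IZ}^G\chi_j$ given by $(x,y)\mapsto x-\iota y$.

\begin{lem}\label{onexi}
If $\xi$ and $\xi'$ have the same type $\epsilon$ for $j$, then $w_j(\xi')\in\F[K]\,w_j(\xi)$.
\end{lem}

\begin{proof}
Choose an element of $\cO[K]$ carrying the $\xi$-eigenline of $\sigma_{j,\epsilon}$ onto its $\xi'$-eigenline. Let $\eta$ be its composite with the projector onto the $\xi'$-eigenspace. In the lifts $\ind_I^K\psi$ and $\ind_I^K\psi^s$ of $\cI_j$ and $\cI_j'$, the element $\eta$ takes the basis vectors for $\xi$ to $u$ and $u'$ times those for $\xi'$, where $u,u'$ are units. Since $\eta$ commutes with $\cT$, we have $u\cJ_j(\xi')=u'\cJ_j(\xi)$. So $\eta w_j(\xi)$ is a nonzero multiple of $w_j(\xi')$.
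\end{proof}

We compute $\bar W$ for a class of lattices which will also cover Theorem \ref{C}. Let $L$ be an $I$-stable monomial lattice with the following properties.
\begin{itemize}
\item[(a)] The entry $s_{j'j}(h)$ is negligible whenever $|j|+|j'|>2\nu$.
\item[(b)] For some ordering of the $e_j$, the action of $I$ on $\bar L$ is triangular, with diagonal entries $\chi_j$.
\item[(c)] For $0\leq n\leq N$, the span $\Fil^n\bar L$ of the $e_j$ with $|j|\geq n$ is $I$-stable, and $I$ acts diagonally on $\gr^n\bar L$ for $n<N$.
\end{itemize}
By Lemma \ref{bound}, $L^\circ$ is such a lattice. Put $\Fil^{N+1}\bar L=0$, and give $\bar L'$, $\bar M$, $\bar M'$ and $\bar W$ the induced filtrations.

\begin{prop}\label{graded}
We have $\gr^n\bar W=\bigoplus_{j\leq r,\,|j|=n}W_j$ for $n<N$, and $\gr^N\bar W=\Fil^N\bar M$. If $L=L^\circ$, then $\bar W$ is the direct sum of these modules.
\end{prop}

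\begin{proof}
Let $\kappa$ be a primitive idempotent belonging to a weight $\sigma$. For each $j$ such that $\sigma$ occurs in $\cI_j$, choose $x_j\in\kappa\Lambda[1,e_j]$ with nonzero image in $\cI_j$. Choose also a linear form $y_j^*$ on $M'$, of the shape ``coefficient of $[h,e_j']$'', which is nonzero on $\kappa\cI_j'$. By (b), and since principal series are multiplicity free, the $x_j$ are a basis of $\kappa M$ and the $y_j^*$ are a basis of the dual of $\kappa M'$. Let $(y_j)$ be the dual basis.

The entry $y^*_{j'}(Sx_j)$ is the integral of $s_{j'j}$ against an $\cO$-valued measure. By (a) and Lemma \ref{disjoint}, it is negligible unless $j=j'$ and $|j|\leq\nu$, and at most one such $j$ occurs. If none occurs, then $\kappa\bar W=\kappa\bar M=\kappa\Fil^N\bar M$.

Otherwise $\sigma=\sigma_{j,\epsilon}$, and all the other indices $j'$ have $|j'|\geq N$. We then take $\xi$ and $\kappa=\kappa_j$ as in Proposition \ref{entry}. We take $x_j=\kappa F_{\xi-b+j}[1,e_j]$, and we let $y_j^*$ be the coefficient of $[g_1,e_j']$. The remaining entry is $\lambda=\int s_{jj}\,d\mu_j$. So $\kappa\bar W$ is the sum of $\kappa\Fil^N\bar M$ and the reduction of the line through $(a_px_j,\lambda y_j)$.

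The vectors $\bar x_j,\bar y_j$ lie in $\Fil^{|j|}$. Their images in $\gr^{|j|}$ are $F_{\xi-b+j}[1,e_j]$ and $F_{\xi-j}[1,e_j']$. By Proposition \ref{entry}, the line therefore has image $\F w_j(\xi)$. If $L=L^\circ$, then $\bar x_j\in\cI_j$ and $\bar y_j\in\cI'_j$, so the line is $\F w_j(\xi)$ itself.

A finite-dimensional representation $U$ is generated by the subspaces $\kappa U$, with one $\kappa$ for each weight. Together with Lemma \ref{onexi}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $L=L^\circ$. By Proposition \ref{graded}, $\bar d$ is the direct sum of the $d_j$ and an isomorphism. Since $k$ is not exceptional, $\bar d$ is injective by the proof of Theorem \ref{A}. So every $d_j$ is injective, and $\bar\Theta^\circ_{k,a_p}=\bigoplus\pi_j$.

Let $\kappa$ be the idempotent used above for $\sigma_{j,\epsilon}$. We saw that $\kappa W_j$ is a line. It lies in $\cI_j$ if $v(\gamma_{j+\epsilon})>\nu$, in $\cI_j'$ if $v(\gamma_{j+\epsilon})<\nu$, and in neither if $v(\gamma_{j+\epsilon})=\nu$. If equality never holds, $W_j$ is thus the sum of a submodule of $\cI_j$ and a submodule of $\cI_j'$, whose constituents are given by these two inequalities. This is (2).

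If $\nu<v(\gamma_j)$ then $W_j=\cI_j$, and if $\nu>v(\gamma_{j+\one})$ then $W_j=\cI'_j$. In both cases $\pi_j=0$. Otherwise $W_j$ contains neither $\cI_j$ nor $\cI_j'$. As $\chi_j\neq\chi_j^s$, it then meets $[1,\chi_j\oplus\chi_j^s]$ trivially, and Lemma \ref{leaf} shows that $x\neq0$ in $\pi_j$. This is (1).

In the first case of (3), the relations of type $\epsilon\neq0$ kill exactly the radical of $\cI_j$. The quotient by them is $\ind_{KZ}^G\sigma_{j,0}$, in which
\[
Tx=\sum_z\mat p{[z]}01x=\sum_zg_z\beta x.
\]
By \eqref{jacobi}, a relation of type $0$ says that $(T-\overline{a_p/\gamma_j})F_{\xi-b+j}x=0$. Since $F_{\xi-b+j}x$ generates $\sigma_{j,0}$, the claim follows.

In the second case of (3), $W_j$ is the sum of the radical of $\cI_j'$ and the socle of $\cI_j$. The quotient by the former is $\ind_{KZ}^G\sigma_{j,\one}$, generated by $\beta x$. The latter is generated by $\sum_zg_zx=T(\beta x)$.
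\end{proof}

\section{The standard lattice}

Let $L_0\subset V$ be the polynomials with coefficients in $\cO$, so that $\Theta(L_0)=\Theta_{k,a_p}$. Choose $\delta\in E$ with
\[
\nu<v(\delta)<\min\bigl(N,\ \lfloor2\nu\rfloor+1-\nu\bigr),
\]
and put $L^\flat=\tau L_0+\delta L_0$. This is an $I$-stable monomial lattice, with $\rho_j=p^{|j|}$ for $|j|\leq\nu$ and $\rho_j=\delta$ for $|j|>\nu$.

\begin{lem}\label{flat}
The lattice $L^\flat$ satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}. If $r_i\geq pN$ for all $i$, then $\Theta(L^\flat)=a_p\Theta_{k,a_p}$.
\end{lem}

\begin{proof}
By \eqref{s}, $v(s_{j'j})\geq|j'|+v(\rho_j)-v(\rho_{j'})$. If $|j|>\nu$, this is at least $v(\delta)>\nu$. If $|j|\leq\nu$ and $|j|+|j'|>2\nu$, it equals $|j|+|j'|-v(\delta)>\nu$. This proves (a).

An upper unipotent element of $I$ adds to $e_j$ integral multiples of $(\rho_j/\rho_{j'})e_{j'}$ with $j'\leq j$, $j'\neq j$. These vanish mod $\varpi$ unless $|j|,|j'|>\nu$. A lower unipotent element of $I$ adds integral multiples of $p^{|j'|-|j|}(\rho_j/\rho_{j'})e_{j'}$ with $j'\geq j$, $j'\neq j$. These vanish mod $\varpi$ unless $|j|,|j'|\leq\nu$. This proves (b) and (c).

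By \eqref{T}, $a_p\Theta_{k,a_p}\subset\Theta(\tau L_0)\subset\Theta(L^\flat)$. Conversely, $[1,e_j]\in a_p\Theta_{k,a_p}$ for $|j|>\nu$, since $v(\delta)>\nu$. For $|j|\leq\nu$, consider
\[
u=X^j\,Y^{r-j-N(p-1)\one}\bigl(Y^{(p-1)\one}-X^{(p-1)\one}\bigr)^N\in L_0.
\]
Then $\tau u\equiv e_j$ mod $p^NL_0$. Also $u(X,-[z]X+pY)\in p^NL_0$ for every $z$. For $z\neq0$ this is due to the last factor, and for $z=0$ to the inequality $|r|-|j|-Nf(p-1)\geq N$. By \eqref{T}, $[\beta,e_j]\in a_p[1,u]+p^N\Theta_{k,a_p}\subset a_p\Theta_{k,a_p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $L=L^\flat$. The map $\bar d$ respects the filtrations. By Proposition \ref{graded}, $\gr\bar d$ is the direct sum of the injective maps $d_j$ and an isomorphism. So $\bar d$ is injective, and its cokernel has the stated filtration. This cokernel is isomorphic to $\bar\Theta_{k,a_p}$, by Proposition \ref{present} and Lemma \ref{flat}.

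An irreducible quotient $\pi$ of $\bar\Theta_{k,a_p}$ is a quotient of some nonzero $\pi_j$. If $\nu\notin\Z$, then $v(\gamma_j)<\nu<v(\gamma_{j+\one})$ by Theorem \ref{B}(1). By Theorem \ref{B}(2), both $\langle Kx\rangle$ and $\langle K\beta x\rangle$ then have dimension less than $q+1$. By \eqref{BL}, $\pi$ is supersingular.
\end{proof}

\end{document}
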